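\documentclass{amsart}
\usepackage{amsmath, amssymb}
\usepackage[hidelinks]{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fin}{\operatorname{Fin}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\An}{\operatorname{An}}
\newcommand{\Var}{\operatorname{Var}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\title{Function fields and weak second-order logic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be the function field of a variety of dimension at least two over an algebraically closed field $K$. We prove that the pure field $F$ is bi-interpretable with $K$ equipped with a sort for its finite subsets. This solves Pop's problem of elementary equivalence versus isomorphism for these fields: a single first-order sentence characterizes $F$ up to isomorphism among the function fields over $K$. In particular, in each dimension at least two, rationality is a first-order property of the function field. We also show that $\Z$ and $\C[x,y]$ are definable in $\C(x,y)$, and that $\C(x,y)$ is not elementarily equivalent to $\overline\Q(x,y)$.
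\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
Elementary equivalence of function fields over an algebraically closed field $K$ was first investigated for curves, by Duret \cite{Dur1,Dur2} and later by Pierce \cite{Pie} and Vidaux \cite{Vid}. In arbitrary dimension, Pop \cite{Pop} proves that elementarily equivalent function fields over $K$ have the same transcendence degree, and that they are isomorphic if one of them is of general type. Whether the last hypothesis can be dropped is the geometric case of his problem of \emph{elementary equivalence versus isomorphism}. We give a positive answer in every dimension $\geq 2$. The difficulty is that non-isomorphic function fields can embed in each other, as happens for unirational varieties which are not rational. To tell such fields apart, we find a formula which says that a given tuple generates the field.

The formula comes from a bi-interpretability result. Let $(K,\Fin(K))$ be the field $K$ with a second sort for its finite subsets and the membership relation. In characteristic zero, Berarducci and Gallinaro \cite{BG} show that this structure is bi-interpretable with the poset $\Var(K)$ of points and irreducible curves of the projective plane. We prove a birational counterpart of their theorem, valid in every characteristic: \emph{the function field $F$ of any variety of dimension at least two over $K$, in the language of rings, is bi-interpretable with $(K,\Fin(K))$} (Theorem \ref{thm:biint}). Along the way we show that the finitely generated $K$-subalgebras of $F$, its divisorial valuation rings and its prime field are all definable (Corollary \ref{cor:definable}).

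It follows that one sentence with parameters from $K$ determines $F$ up to $K$-isomorphism among all function fields over $K$, so it determines the variety up to birational equivalence (Theorem \ref{thm:birational}). Likewise, one sentence without parameters determines $F$ among them up to field isomorphism. We also allow the constant field to vary and give a complete classification up to elementary equivalence (Theorem \ref{thm:classification}). The theory of $F$ turns out to depend on the transcendence degree of $K$. For instance $\overline\Q(x,y)\not\equiv\C(x,y)$, although $\overline\Q\equiv\C$.

The proof has three steps. The first is due to Pop: algebraic dependence over $K$ is definable in $F$. The second is to recover the powers from algebraic dependence. Suppose that $u,v$ are independent, and that $a$, $b$, $ab$ are non-zero and algebraic over $K(u)$, $K(v)$, $K(uv)$ respectively. Then, up to constants, $a=u^q$ and $b=v^q$ for the same rational number $q$. This gives an interpretation of $\Z$ for which ``$a$ is a $d$-th power'' is a definable relation between $a$ and $d$ (Theorem \ref{thm:powers}). Configurations of this kind are familiar from the study of algebraically closed subfields \cite{AR,EH}, and arithmetic was interpreted in lattices of such subfields in \cite{MRRS}.

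The third step is the main new point. Given $w_0,\ldots,w_N\in F^*$ and pairwise coprime integers $d_0,\ldots,d_N$, the Chinese remainder theorem, applied to the exponents, yields a single element of $F^*$ which is congruent to $w_i$ modulo $d_i$-th powers for every $i$. This congruence does not determine $w_i$. However, the $abc$ theorem for function fields shows that, for a suitable $x\in F$ and large $d_i$, the classes of $w_i$, $w_i+1$ and $w_i+x$ do determine it. We thus obtain a multiplicative version of G\"odel's $\beta$-function, which codes all finite sequences of elements of $F$ (Theorem \ref{thm:beta}).

We end with some related results. Undecidability of function fields of dimension at least two over $\C$ is known, even for the existential theory, by work of Kim and Roush \cite{KR} and Eisentr\"ager \cite{Eis}. Their models of arithmetic come from elliptic curves and do not provide a coding of sequences of field elements. For polynomial rings the connection with weak second-order logic is due to Bauval \cite{Bau}.

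The arithmetic case of Pop's problem concerns fields finitely generated over the prime field. The strategy of solving it by a bi-interpretation is due to Scanlon \cite{Sca1}, building on \cite{Rum,Poo}. It was completed by Dittmann and Pop \cite{DP}, with a hypothesis on resolution of singularities in characteristic two. Becher, Daans and Dittmann \cite{BDD} define valuations and finitely generated subalgebras in function fields of curves over global fields and over certain large fields which are not algebraically closed. In \cite{Rum,DP,BDD} one starts by defining valuations, using local-global principles. Here we need no local-global principle, and the valuations are obtained at the end. To our knowledge the definability of $\C[x,y]$ in $\C(x,y)$ was open.

Our method does not apply to curves, where algebraic dependence carries no information. In particular we do not settle whether $\C(t)$ is decidable, for which see \cite{Sca2}. This field has recently been shown to have the strict order property \cite{CFTY,DF}.

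\subsection{Organisation of the paper}
Section \ref{sec:prelim} collects what we need about interpretations and finite sequences. In Section \ref{sec:heights} we prove the $abc$ inequality and the uniqueness statement on which the coding rests.

In Sections \ref{sec:dependence}, \ref{sec:powers} and \ref{sec:coding} we carry out the three steps described above. The bi-interpretability result is proved in Section \ref{sec:biint} and applied to Pop's problem in Section \ref{sec:pop}.

In Section \ref{sec:complex} we transfer the main results of \cite{BG} to function fields.

\section{Model theoretic preliminaries}\label{sec:prelim}

\subsection{Interpretations}
Fields are structures in the language of rings. When we speak of definability in a structure $M$ we work in $M^{eq}$, so that definable quotients are available, and we allow parameters unless otherwise stated. Two structures are \emph{bi-interpretable} if each is interpretable in the other and each is definably isomorphic to the copy of itself obtained by composing the two interpretations.

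Following \cite{BG}, given a definable set $X$, we say that $\Fin(X)$ is \emph{internal} to $M$ if the finite subsets of $X$ are exactly the members of some definable family.

\subsection{Finite sequences}
Suppose that an interpretation of $(\N,+,\cdot)$ in $M$ has been fixed.

\begin{defn}
A \emph{$\beta$-function} for a definable set $X$ is a definable function $\beta:C\times\N\to X$, where $C$ is a definable set, with the following property: for all $N\in\N$ and $z_0,\ldots,z_N\in X$ there is $c\in C$ such that $\beta(c,i)=z_i$ for all $i\leq N$.
\end{defn}

For each $m$ we fix a recursive bijective enumeration $(\mu_i)_{i\in\N}$ of the monomials in the variables $\mathtt X=(\mathtt X_1,\ldots,\mathtt X_m)$.

\begin{lem}\label{lem:poly}
Let $R$ be a definable field with a $\beta$-function and let $R_0$ be a definable subfield of $R$.
\begin{enumerate}
\item If $g:\N\to R$ is definable, then so are $N\mapsto\sum_{i<N}g(i)$ and $N\mapsto\prod_{i<N}g(i)$, uniformly in the parameters of $g$.
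\item $\Fin(R_0)$ is internal to $M$.
\item The ring $R_0[\mathtt X]$ is interpretable in such a way that the coefficient of $\mu_i$ in a polynomial $p$ is a definable function of $(p,i)$. The evaluation map $R_0[\mathtt X]\times R^m\to R$ is definable.
\end{enumerate}
These definitions need no further parameters, and they depend only on $m$ and on the formulas defining the data.
\end{lem}

\begin{proof}
(1) The sum equals $s$ if and only if there is $c\in C$ with $\beta(c,0)=0$, $\beta(c,N)=s$, and $\beta(c,i+1)=\beta(c,i)+g(i)$ for all $i<N$. Products are treated in the same way.

(2) Let $C_0$ be the set of pairs $(c,N)$ such that $\beta(c,i)\in R_0$ for all $i<N$. The sets $\{\beta(c,i)\mid i<N\}$ with $(c,N)\in C_0$ are the finite subsets of $R_0$.

(3) Let $(c,N)\in C_0$ represent $\sum_{i<N}\beta(c,i)\mu_i$. The coefficient function is definable, hence so are equality and addition of polynomials. The coefficients of a product are finite sums of products of coefficients, indexed by the recursive relation $\mu_i\mu_j=\mu_l$, so they are definable by (1). Again by (1), we can define $(t,i)\mapsto\mu_i(t)$ for $t\in R^m$, and then $\sum_{i<N}\beta(c,i)\mu_i(t)$.
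\end{proof}

\subsection{Weak second-order structures}

\begin{fact}[{\cite[Proposition 3.3 and Lemma 3.4, with their proofs]{BG}}]\label{fact:pairs}
Let $K$ be an infinite field. Then $\Fin(K^2)$ is internal to $(K,\Fin(K))$, and $(\N,+,\cdot)$ is interpreted in this structure as the quotient of $\Fin(K)$ by the relation of having the same cardinality. The formulas involved have no parameters and do not depend on $K$.
\end{fact}

\begin{lem}\label{lem:wso-beta}
If $K$ is an infinite field, then $K$ has a $\beta$-function in $(K,\Fin(K))$, given by a formula without parameters which does not depend on $K$.
\end{lem}

\begin{proof}
Let $S,T\in\Fin(K^2)$ and $i\in\N$. Consider the elements $z$ for which there is $t$ such that $(t,z)\in S$ and $\{t'\mid (t,t')\in T\}$ has cardinality $i$. If there is exactly one such $z$ we put $\beta(S,T,i)=z$, and otherwise we put $\beta(S,T,i)=0$. To code $z_0,\ldots,z_N$, choose distinct $t_0,\ldots,t_N\in K$ and take $S=\{(t_i,z_i)\mid i\leq N\}$ and $T=\{(t_i,t_j)\mid j<i\leq N\}$.
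\end{proof}

We write $\td(K)\in\N\cup\{\infty\}$ for the transcendence degree of $K$ over its prime field, making no distinction between infinite cardinals.

\begin{lem}\label{lem:back-forth}
Let $K,K'$ be algebraically closed fields with $\td(K)=\td(K')=\infty$. Let $c$ be a finite tuple from $K$ and let $\iota$ be an embedding into $K'$ of the subfield generated by $c$. Then $(K,\Fin(K),c)\equiv(K',\Fin(K'),\iota c)$.
\end{lem}

\begin{proof}
Consider the extensions of $\iota$ to isomorphisms between finitely generated subfields of $K$ and $K'$, and let each of them act also on the finite subsets of its domain. These maps are partial isomorphisms. They have the back and forth property, because $K$ and $K'$ are algebraically closed and of infinite transcendence degree over every finitely generated subfield. Hence they are elementary.
\end{proof}

\section{Heights in function fields}\label{sec:heights}

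By a \emph{function field} $F/K$ we mean a finitely generated extension $F$ of an algebraically closed field $K$. We call $K$ the field of \emph{constants}, and the transcendence degree of $F$ over $K$ the \emph{dimension} of $F$.

In this section $F/K$ has positive dimension. We fix a normal projective variety $V\subseteq\mathbb P^l$ over $K$ with function field $F$. Each prime divisor $P$ of $V$ has a degree $\deg P\geq1$ and gives a discrete valuation $\ord_P$ on $F$. Principal divisors have degree zero, and a function without poles is constant.

\begin{defn}
For $f\in F^*$ we put
\[
h(f)=\sum_P\max\{0,-\ord_P(f)\}\deg P,\qquad \rho(f)=\sum_{\ord_P(f)\neq0}\deg P.
\]
We also put $h(0)=0$.
\end{defn}

Thus $h(f)\in\N$, and $h(f)=0$ if and only if $f\in K$. For $f,g\in F^*$ and $d\in\Z$ we have
\begin{gather*}
h(f^d)=|d|\,h(f),\qquad h(fg)\leq h(f)+h(g),\qquad h(f+g)\leq h(f)+h(g),\\
\rho(f)\leq 2h(f),\qquad \rho(fg^d)\leq\rho(f)+\rho(g).
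\end{gather*}
In particular $h(f+1)=h(f)$.

The next lemma is a form of the $abc$ theorem of Stothers and Mason \cite{Sto,Mas}. The usual argument with logarithmic derivatives works in any dimension, and we include it.

\begin{lem}\label{lem:abc}
Let $\delta$ be a $K$-derivation of $F$. There is $B\in\N$ such that
\[
h(f)\leq\rho(f)+\rho(f+1)+B
\]
for every $f\in F$ with $\delta f\neq0$.
\end{lem}

\begin{proof}
Cover $V$ by finitely many affine open sets and choose finitely many generators for each of their coordinate rings. Let $D=\sum_P D_P P$ be an effective divisor which bounds the poles of $\delta g$ for all these generators $g$. The local ring $\mathcal O_P$ of a prime divisor is a localization of one of the coordinate rings, so the Leibniz rule gives $\ord_P(\delta g)\geq-D_P$ for all $g\in\mathcal O_P$.

Given $g\in F^*$, write $g=\pi^e\varepsilon$, where $\pi$ is a uniformizer and $\varepsilon$ is a unit of $\mathcal O_P$. Then $\delta g/g=e\,\delta\pi/\pi+\delta\varepsilon/\varepsilon$. Hence $\ord_P(\delta g/g)$ is at least $-D_P-1$, and it is at least $-D_P$ if $e=0$.

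Now suppose $\delta f\neq0$, so that $f\neq0,-1$. Let $R$ be the sum of the prime divisors occurring in $\dv(f)$ or $\dv(f+1)$. Put $\lambda=\delta f/f$ and $\lambda'=\delta(f+1)/(f+1)$. By the above, the divisors $\dv(\lambda)+D+R$ and $\dv(\lambda')+D+R$ are effective. The second one therefore bounds the poles of $\lambda/\lambda'=1+1/f$. It follows that
\[
h(f)=h(1+1/f)\leq\deg D+\deg R\leq\deg D+\rho(f)+\rho(f+1).\qedhere
\]
\end{proof}

We deduce that an element of $F$ can be recovered from three classes modulo $d$-th powers, when $d$ is large compared with its height.

\begin{prop}\label{prop:unique}
Let $x\in F$ and suppose that $\delta x\neq0$ for some $K$-derivation $\delta$ of $F$. Let $z\in F\setminus\{0,-1,-x\}$. Then for every sufficiently large $d\in\N$, the only $w\in F$ such that
\[
\frac wz,\quad\frac{w+1}{z+1},\quad\frac{w+x}{z+x}
\]
all belong to $(F^*)^d$ is $w=z$.
\end{prop}

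\begin{proof}
Let $B$ be given by Lemma \ref{lem:abc} for $\delta$ and put $H=h(z)+h(x)$. Since $x\notin K$, we have $H\geq1$. We show that every $d>22H+2B$ works. Note that $d\geq8$.

Let $w$ be as in the statement. For $s\in\{0,1,x\}$ write $w+s=(z+s)g_s^d$ with $g_s\in F^*$. Since $h(z+s)\leq H$ and $h(w+s)\leq h(w)+H$, we have
\begin{equation}\label{eq:root}
d\,h(g_s)\leq h(w)+2H,
\end{equation}
and consequently
\begin{equation}\label{eq:radical}
\rho(w+s)\leq\rho(z+s)+\rho(g_s)\leq 2H+\tfrac14\bigl(h(w)+2H\bigr).
\end{equation}

If $\delta w\neq0$, Lemma \ref{lem:abc} gives $h(w)\leq\rho(w)+\rho(w+1)+B$. If $\delta w=0$, then $\delta(w/x)=-w\,\delta x/x^2$ is non-zero, because $w\neq0$. In this case we apply the lemma to $w/x$ and get
\[
h(w)\leq H+\rho\Bigl(\frac wx\Bigr)+\rho\Bigl(\frac{w+x}{x}\Bigr)+B\leq\rho(w)+\rho(w+x)+5H+B.
\]
In both cases \eqref{eq:radical} yields $h(w)\leq\frac12h(w)+10H+B$, that is, $h(w)\leq20H+2B$. By \eqref{eq:root} and the choice of $d$ we get $h(g_s)=0$. So the elements $\gamma_s=g_s^d$ lie in $K$.

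Substituting $w=\gamma_0z$ in the equations for $w+1$ and $w+x$, we obtain
\[
(\gamma_0-\gamma_1)z=\gamma_1-1,\qquad(\gamma_0-\gamma_x)z=(\gamma_x-1)x.
\]
If $z\notin K$, the first equation forces $\gamma_0=\gamma_1=1$. If $z\in K$, the second forces $\gamma_x=1$, as $x\notin K$, and then $\gamma_0=1$, as $z\neq0$. Hence $w=z$.
\end{proof}

\section{Defining algebraic dependence}\label{sec:dependence}

The results of this section are known \cite{Dur1,Pop}. We give the proofs in order to keep track of how the formulas depend on the field. Let $\kappa_n(a)$ be the formula $\exists b\,(b^n=a^n+1)$.

\begin{lem}\label{lem:constants}
Let $F/K$ be a function field of positive dimension. Then $\kappa_n$ defines $K$ in $F$ for every large $n$ which is not divisible by the characteristic.
\end{lem}

\begin{proof}
Every constant satisfies $\kappa_n$. Fix an $F$-basis $\delta_1,\ldots,\delta_r$ of the space of $K$-derivations of $F$. Their common kernel is $K$ in characteristic zero, and $F^p$ in characteristic $p>0$. Let $B$ satisfy Lemma \ref{lem:abc} for all the $\delta_i$.

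Suppose that $b^n=a^n+1$ with $a\notin K$, so that $h(b)=h(a)\geq1$. In characteristic $p$, if $a$ is a $p$-th power then so is $b$, and taking $p$-th roots gives a solution of smaller height. So in any characteristic we may assume that $\delta_ia\neq0$ for some $i$. Then $\delta_i(a^n)\neq0$, and Lemma \ref{lem:abc} gives $n\,h(a)\leq\rho(a)+\rho(b)+B\leq4h(a)+B$. Hence $n\leq B+4$.
\end{proof}

\begin{defn}
Given $\ell\in\{2,3\}$ and $t=(t_1,\ldots,t_m)\in F^m$, consider the form of degree $\ell$ in $\ell^m$ variables
\[
Q_{\ell,t}=\sum_{i\in\{0,\ldots,\ell-1\}^m}t_1^{i_1}\cdots t_m^{i_m}\,\mathtt Y_i^{\ell}.
\]
Let $\An_m(t)$ be the formula saying that at least one of $Q_{2,t}$ and $Q_{3,t}$ has no non-trivial zero.
\end{defn}

\begin{lem}[Pop]\label{lem:pop}
Let $F/K$ be a function field of dimension $r$ and let $m\geq1$.
\begin{enumerate}
\item If $F\models\An_m(t)$, then $t$ is algebraically independent over $K$.
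\item If $r\geq1$ and $t\in F^r$ is a transcendence basis over $K$, then $F\models\An_r(t-a)$ for some $a\in K^r$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By the Tsen--Lang theorem \cite{Lang}, over a field of transcendence degree at most $j$ over $K$, every form of degree $\ell$ in more than $\ell^j$ variables has a non-trivial zero. If $t$ is dependent, this applies to $K(t)$ with $j=m-1$.

(2) Let $F_s$ be the separable closure of $K(t)$ in $F$. Choose a primitive element of $F_s/K(t)$ whose monic minimal polynomial has coefficients in $K[t]$, and a point $a\in K^r$ where the discriminant of this polynomial does not vanish. By Hensel's lemma the polynomial has a root in $K[[t_1-a_1,\ldots,t_r-a_r]]$. The lexicographic valuation on power series then gives a valuation on $F_s$ with value group $\Z^r$, for which the values of the $t_j-a_j$ form the standard basis.

Extend this valuation to $F$ and let $\Lambda$ be the value group. In characteristic zero $\Lambda=\Z^r$. In characteristic $p$ we have $\Lambda\subseteq\Z[1/p]^r$, because $F/F_s$ is purely inseparable. Choose $\ell\in\{2,3\}$ different from the characteristic. The coefficients of $Q_{\ell,t-a}$ have pairwise distinct values modulo $\ell\Lambda$. So at any non-zero vector the non-zero terms of this form have distinct values, and their sum is not zero.
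\end{proof}

\begin{defn}
For $r\geq2$ and $n\geq1$, let $\mathcal C_{r,n}$ be the class of function fields of dimension $r$ in which $\kappa_n$ defines the constants. We say that a definition or an interpretation is \emph{uniform} if, on each class $\mathcal C_{r,n}$, it is given by fixed formulas without parameters.
\end{defn}

By Lemma \ref{lem:constants}, every function field of dimension $r\geq2$ belongs to some $\mathcal C_{r,n}$. We write $u\sim v$ if $u$ and $v$ are algebraically dependent over the constants.

\begin{prop}\label{prop:dependence}\mbox{}
\begin{enumerate}
\item There is a sentence $\chi_{r,n}$ which holds in a function field if and only if it belongs to $\mathcal C_{r,n}$.
\item The relation $\sim$ is uniformly definable.
\end{enumerate}
\end{prop}

\begin{proof}
(1) If $\An_m(t_1,\ldots,t_m)$ holds, then so does $\An_j(t_1,\ldots,t_j)$ for $j\leq m$. Hence, by Lemma \ref{lem:pop}, the dimension is $r$ if and only if $\An_r$ is satisfiable and $\An_{r+1}$ is not.

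The set defined by $\kappa_n$ always contains the constants. It equals the set of constants if and only if each of its elements has a square root in it. Indeed, an element which is a $2^j$-th power for every $j$ has height zero.

(2) By Lemma \ref{lem:pop}, $u\not\sim v$ if and only if there are $t_3,\ldots,t_r\in F$ and $a\in K^r$ such that $\An_r((u,v,t_3,\ldots,t_r)-a)$ holds.
\end{proof}

\section{Defining the powers}\label{sec:powers}

From now on $F/K$ is a function field of dimension $r\geq2$.

\begin{defn}
Let $u\in F\setminus K$, $a\in F^*$ and $q\in\Q$. We write $a\approx u^q$ if $a^m/u^{qm}\in K$ for some positive integer $m$ with $qm\in\Z$.
\end{defn}

Since $u$ is transcendental over $K$, the pair $(u,a)$ determines $q$. Since $K$ is algebraically closed, for $d\in\Z$ the relation $a\approx u^d$ means that $a/u^d\in K$.

The following proposition belongs to the circle of ideas of \cite{AR,EH}. We give a direct proof by valuations.

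\begin{prop}\label{prop:triangle}
Let $u,v\in F$ be algebraically independent over $K$ and let $a,b\in F^*$. The following are equivalent:
\begin{enumerate}
\item $a\sim u$, $b\sim v$ and $ab\sim uv$.
\item There is $q\in\Q$ such that $a\approx u^q$ and $b\approx v^q$.
\end{enumerate}
\end{prop}

\begin{proof}
If (2) holds, then also $ab\approx(uv)^q$, and (1) follows.

Assume (1). Then $K(u,a)$ and $K(v,b)$ are the function fields of smooth projective curves $C$ and $D$. They are algebraically independent over the algebraically closed field $K$, so their compositum in $F$ is the function field of $C\times D$. As $ab$ is algebraic over $K(uv)$, we have:
\begin{itemize}
\item[$(*)$] Let $\nu$ be a valuation of $K(C\times D)$ which is trivial on $K$. If $\nu(uv)=0$ and the residue of $uv$ is transcendental over $K$, then $\nu(ab)=0$.
\end{itemize}
Indeed, such a valuation is trivial on $K(uv)$, hence on the elements algebraic over it.

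Let $P\in C$ be neither a zero nor a pole of $u$. Along the divisor $\{P\}\times D$ the function $uv$ has residue $u(P)v$ and $b$ is a unit. So $(*)$ gives $\ord_P(a)=0$. In the same way, $\ord_Q(b)=0$ if $Q\in D$ is neither a zero nor a pole of $v$.

Next let $P\in C$ and $Q\in D$ be such that $e=\ord_P(u)$ and $f=\ord_Q(v)$ satisfy $ef<0$. Let $s,t$ be local parameters at $P,Q$, so that the completed local ring of $C\times D$ at $(P,Q)$ is $K[[s,t]]$. Let $\nu$ be the monomial valuation with $\nu(s)=|f|$ and $\nu(t)=|e|$. The Laurent monomial $s^et^f$ has value zero, and so does every non-zero element of $K[s^et^f]$. Hence its residue is transcendental over $K$. Moreover $uv$ is the product of $s^et^f$ and a unit of $K[[s,t]]$, and the residue of this unit lies in $K^*$. By $(*)$ we get $|f|\ord_P(a)+|e|\ord_Q(b)=0$, that is,
\[
\frac{\ord_P(a)}{\ord_P(u)}=\frac{\ord_Q(b)}{\ord_Q(v)}.
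\]

Both $u$ and $v$ have zeros and poles. It follows that these ratios take a single value $q$ at the zeros of $u$ and the poles of $v$, and a single value $q'$ at the poles of $u$ and the zeros of $v$. Thus $\dv(a)=q\,(u)_0-q'\,(u)_\infty$ on $C$, and taking degrees gives $q=q'$. We conclude that $\dv(a)=q\dv(u)$ on $C$ and $\dv(b)=q\dv(v)$ on $D$, which implies (2).
\end{proof}

\begin{thm}\label{thm:powers}
There is a uniform interpretation of $(\Z,+,\cdot)$ in $F$ for which the action $(d,u)\mapsto u^d$ of $\Z$ on $F^*/K^*$ is uniformly definable. In particular $(\N,+,\cdot)$ is uniformly interpretable, and the set
\[
\{(a,d)\in F^*\times\N\mid d\geq1,\ a\in(F^*)^d\}
\]
is uniformly definable.
\end{thm}

\begin{proof}
Let $E$ be the set of pairs $(u,a)\in(F\setminus K)\times F^*$ such that $a\approx u^q$ for some $q\in\Q$, and denote this exponent by $q(u,a)$. Say that $(u,a)$ and $(v,b)$ are \emph{linked} if $u\not\sim v$, $a,b\neq0$, and condition (1) of Proposition \ref{prop:triangle} holds. This relation is uniformly definable by Proposition \ref{prop:dependence}. By Proposition \ref{prop:triangle}, linked pairs belong to $E$ and have the same exponent.

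Conversely, suppose that $(u,a),(u',a')\in E$ have the same exponent $j/m$, with $m\geq1$. There is $y\in F$ with $y\not\sim u$ and $y\not\sim u'$. Indeed, if $u\not\sim u'$ we can take $y=u+u'$. If $u\sim u'$ we can take any $y\not\sim u$, and there is one because $r\geq2$. Then both pairs are linked to $(y^m,y^j)$.

So two pairs, possibly equal, are linked to a common pair exactly when they lie in $E$ and have the same exponent. Hence $E$ and equality of exponents are definable, and the quotient can be identified with $\Q$.

A rational number $q$ is an integer if and only if for every $u\notin K$ there is $a$ with $q(u,a)=q$. To see that the condition is sufficient, choose $u$ with $\ord_P(u)=1$ for some prime divisor $P$, and note that $q=\ord_P(a)$. Thus $\Z$ is a definable subset of the quotient.

For $d\in\Z$ and $u,a\in F^*$, we have $a/u^d\in K$ if and only if either $u,a\in K$, or $(u,a)\in E$ and $q(u,a)=d$. This defines the action of $\Z$ on $F^*/K^*$. The action is faithful, so the identities $u^{d+d'}=u^du^{d'}$ and $u^{dd'}=(u^d)^{d'}$ define the sum and the product of $\Z$. The subset $\N$ is defined by Lagrange's four squares theorem. Finally, every constant is a $d$-th power, so $a\in(F^*)^d$ if and only if $a/u^d\in K$ for some $u\in F^*$.
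\end{proof}

\section{Coding finite sequences}\label{sec:coding}

We work with the copy of $\N$ given by Theorem \ref{thm:powers}.

\begin{thm}\label{thm:beta}
Let $F/K$ be a function field of dimension at least two. Then $F$ has a uniformly definable $\beta$-function. In particular $\Fin(F)$ is internal to the field $F$.
\end{thm}

\begin{proof}
A code is a tuple $c=(x,y,a_0,a_1,a_2,m)\in F^2\times(F^*)^3\times\N$. Given $c$ and $i\in\N$, put $d_i=1+(i+1)m$ and consider the following condition on $w\in F$:
\begin{equation}\label{eq:code}
\frac{w}{a_0},\quad\frac{w+1}{a_1},\quad\frac{w+x}{a_2}\quad\text{are non-zero $d_i$-th powers in $F$.}
\end{equation}
If exactly one $w$ satisfies \eqref{eq:code} we put $\beta(c,i)=w-y$, and otherwise we put $\beta(c,i)=0$. By Theorem \ref{thm:powers} this function is uniformly definable.

We must show that every sequence $z_0,\ldots,z_N\in F$ has a code. Let $x$ be a member of a separating transcendence basis of $F/K$, so that $\delta x=1$ for some $K$-derivation $\delta$. Choose $y\in F$ such that none of the elements $w_i=z_i+y$ lies in $\{0,-1,-x\}$. Choose a positive multiple $m$ of $N!$ which is so large that the conclusion of Proposition \ref{prop:unique} holds for each $z\in\{w_0,\ldots,w_N\}$ and every $d>m$.

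The numbers $d_0,\ldots,d_N$ are pairwise coprime. Indeed, a prime dividing $d_i$ and $d_j$, with $i<j\leq N$, divides $(j-i)m$. It therefore divides $m$, which is impossible since $d_i\equiv1\pmod m$. By the Chinese remainder theorem there are integers $e_0,\ldots,e_N$ with $e_i\equiv1\pmod{d_i}$ and $e_i\equiv0\pmod{d_j}$ for $j\neq i$. We put
\[
a_0=\prod_{i\leq N}w_i^{e_i},\qquad a_1=\prod_{i\leq N}(w_i+1)^{e_i},\qquad a_2=\prod_{i\leq N}(w_i+x)^{e_i}.
\]
For each $i\leq N$, the elements $a_0,a_1,a_2$ are congruent to $w_i,w_i+1,w_i+x$ modulo $d_i$-th powers. So \eqref{eq:code} says that
\[
\frac{w}{w_i},\quad\frac{w+1}{w_i+1},\quad\frac{w+x}{w_i+x}
\]
are non-zero $d_i$-th powers. By Proposition \ref{prop:unique} the only solution is $w=w_i$. Hence $\beta(c,i)=z_i$.

The last assertion follows from Lemma \ref{lem:poly}(2).
\end{proof}

\begin{rem}
The heights of $a_0,a_1,a_2$ grow with $m$. This causes no circularity, because the bound in Proposition \ref{prop:unique} depends only on $x$ and on the element being recovered.
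\end{rem}

\begin{cor}\label{cor:definable}
Let $F/K$ be a function field of dimension at least two and let $m\geq1$. The following are uniformly definable:
\begin{enumerate}
\item the relations $z\in K[t_1,\ldots,t_m]$ and $z\in K(t_1,\ldots,t_m)$, in the variables $z,t_1,\ldots,t_m$;
\item the ring homomorphism $\Z\to F$, its image, and the prime field;
\item algebraic independence of $t_1,\ldots,t_m$ over the prime field.
\end{enumerate}
Moreover, every localization of a finitely generated $K$-subalgebra of $F$ at a prime ideal is definable with parameters. In particular so is every divisorial valuation ring of $F/K$.
\end{cor}

\begin{proof}
We use Theorem \ref{thm:beta} and Lemma \ref{lem:poly} with $R=F$. For (1), take $R_0=K$ and quantify over polynomials. For (2), note that $N\mapsto\sum_{i<N}1$ is definable. For (3), take for $R_0$ the prime field. Finally, a finitely generated $K$-subalgebra is definable by (1). Its prime ideals are finitely generated, so they are definable, and so are the corresponding localizations.
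\end{proof}

\begin{exa}
In $\C(x,y)$ the subrings $\Z$, $\Q$ and $\overline\Q$ are definable without parameters, and $\C[x,y]$ is definable with parameters $x,y$.
\end{exa}

\section{Bi-interpreting the function field and its constants}\label{sec:biint}

Let $\mathtt X=(\mathtt X_1,\ldots,\mathtt X_{r+1})$. Given an irreducible polynomial $f\in K[\mathtt X]$, we denote by $K_f$ the fraction field of $K[\mathtt X]/(f)$. Since $K$ is perfect, every function field of dimension $r$ over $K$ is $K$-isomorphic to some $K_f$.

\begin{thm}\label{thm:biint}
Let $F/K$ be a function field of dimension at least two. Then the field $F$ is bi-interpretable, with parameters, with $(K,\Fin(K))$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:beta} and Lemma \ref{lem:poly}(2), $\Fin(K)$ is internal to $F$. This gives a uniform interpretation $\Delta$ of $(K,\Fin(K))$ in $F$, whose first sort is the field of constants.

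For the other direction, fix an irreducible $f$ and a $K$-isomorphism $K_f\to F$, and let $t\in F^{r+1}$ be the image of $\mathtt X$. By Lemmas \ref{lem:wso-beta} and \ref{lem:poly}(3), the structure $(K,\Fin(K))$ interprets $K[\mathtt X]$ together with its coefficient function. The element $f$ is definable from its finitely many non-zero coefficients. Taking the quotient by $(f)$ and then the fraction field, we obtain an interpretation $\Gamma$ of $K_f$ in $(K,\Fin(K))$. Its formulas depend only on the set of monomials of $f$, and its parameters are the coefficients of $f$.

It remains to examine the two compositions. First we work in $(K,\Fin(K))$. Applying $\Delta$ to $K_f$ produces the constant field $K_1$ of $K_f$ and a sort for the finite subsets of $K_1$. The natural isomorphism $K\to K_1$ is definable, since it sends an element to the class of a constant polynomial. The induced map on finite subsets is definable as well, because on both sides membership is definable and a set is determined by its elements.

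Now we work in $F$. Applying $\Gamma$ to $\Delta(F)$ produces a copy of $K_f$, and it suffices to show that the map $p\mapsto p(t)$ is definable on the underlying copy of $K[\mathtt X]$. The coefficients of these polynomials are indexed by a second copy $\N'$ of the natural numbers, namely the cardinalities of the finite subsets of $K$. The isomorphism $\N\to\N'$ is definable. It sends $N$ to the cardinality of any subset of $K$ which is listed without repetitions by $\beta(c,0),\ldots,\beta(c,N-1)$ for some code $c$. Hence the coefficient $p_i$ of $\mu_i$ in $p$ is a definable function of $p$ and $i\in\N$. By Lemma \ref{lem:poly}(1), so is $p(t)=\sum_{i<N}p_i\,\mu_i(t)$, where $N$ is any number such that $p_i=0$ for all $i\geq N$.
\end{proof}

\section{Elementary equivalence and isomorphism}\label{sec:pop}

In this section $F$ has dimension at least two, while the function field $L$ with which we compare it is arbitrary. We begin with the case in which the constants are named.

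\begin{thm}\label{thm:birational}
Let $F/K$ be a function field of dimension at least two. There is a sentence with parameters from $K$ which holds in a function field $L/K$ if and only if $L$ is $K$-isomorphic to $F$.
\end{thm}

\begin{proof}
Choose $r,n$ with $F\in\mathcal C_{r,n}$ and an irreducible $f$ such that $F$ is $K$-isomorphic to $K_f$. Let $c$ be the tuple of coefficients of $f$, and let $f_y$ be obtained from $f$ by replacing $c$ with a tuple of variables $y$. Let $\sigma(y)$ be the formula
\[
\chi_{r,n}\ \land\ \exists t_1\ldots t_{r+1}\,\bigl(f_y(t)=0\ \land\ \forall z\ \ z\in K(t)\bigr),
\]
where ``$z\in K(t)$'' stands for the formula of Corollary \ref{cor:definable}(1) for the class $\mathcal C_{r,n}$. Clearly $F\models\sigma(c)$.

Suppose that $L\models\sigma(c)$. By Proposition \ref{prop:dependence}(1) we have $L\in\mathcal C_{r,n}$, so our formulas have their intended meaning in $L$. Hence $L=K(t)$ for a zero $t$ of $f$. Since $L$ has dimension $r$, the kernel of the evaluation map $K[\mathtt X]\to L$ at $t$ is a prime ideal of height one. It contains the non-zero prime ideal $(f)$, so it is equal to it. Therefore $L$ is $K$-isomorphic to $K_f$.
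\end{proof}

We now remove the parameters and allow different constant fields.

\begin{defn}
Two function fields $F/K$ and $L/K'$ \emph{have a common equation} if there are a finitely generated subfield $k\subseteq K$, an embedding $\iota:k\to K'$ and an absolutely irreducible polynomial $f$ over $k$, such that $F$ is $K$-isomorphic to $K_f$ and $L$ is $K'$-isomorphic to $K'_{\iota f}$.
\end{defn}

\begin{thm}\label{thm:classification}
Let $F/K$ and $L/K'$ be function fields, with $F$ of dimension at least two.
\begin{enumerate}
\item $F\equiv L$ if and only if $F$ and $L$ have a common equation and $\td(K)=\td(K')$.
\item There is a sentence $\tau$ without parameters, depending only on $F$, such that, whenever $K'\cong K$, we have
\[
L\models\tau\iff L\equiv F\iff L\cong F.
\]
\end{enumerate}
\end{thm}

\begin{proof}
Let $r,n,f,c,\sigma$ be as in the proof of Theorem \ref{thm:birational}, and let $k_0$ be the prime field of $K$. Reordering $c$, we may assume that $c_1,\ldots,c_e$ is a transcendence basis of $k=k_0(c)$ over $k_0$. Let $g_1,\ldots,g_s$ be polynomials with integer coefficients which generate the ideal of relations of $c$ over $k_0$. By Corollary \ref{cor:definable} there is a formula $\theta(y)$ which, in the members of $\mathcal C_{r,n}$, expresses the following:
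\begin{itemize}
\item the characteristic is that of $K$;
\item $y$ is a tuple of constants and $g_1(y)=\cdots=g_s(y)=0$;
\item $y_1,\ldots,y_e$ are algebraically independent over the prime field.
\end{itemize}
Here characteristic zero is expressed by saying that $\Z\to F$ is injective. Let $\tau$ be the sentence $\exists y\,(\theta(y)\land\sigma(y))$. It holds in $F$.

We claim that if $L\models\tau$, then $L\in\mathcal C_{r,n}$ and $F,L$ have a common equation. The first part holds because $\sigma$ includes $\chi_{r,n}$. Let $c'$ be a witness for $y$. Then $c\mapsto c'$ defines a surjection $k_0[c]\to k_0[c']$ of finitely generated domains over $k_0$. The first has dimension $e$ and the second has dimension at least $e$, so the map is an isomorphism. It extends to an embedding $\iota:k\to K'$. The polynomial $f$ is absolutely irreducible, hence so is $\iota f=f_{c'}$. Since $L\models\sigma(c')$, the argument of Theorem \ref{thm:birational} shows that $L$ is $K'$-isomorphic to $K'_{\iota f}$. The claim is proved.

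(2) Suppose that $K'\cong K$ and that $F,L$ have a common equation, given by $k$, $\iota$ and $f$. As $k$ is finitely generated, transcendence bases of $K/k$ and of $K'/\iota k$ have the same cardinality. So $\iota$ extends to an isomorphism $K\to K'$, which induces an isomorphism $K_f\to K'_{\iota f}$. Together with the claim, this shows that $L\models\tau$ implies $L\cong F$. The other implications are clear.

(1) Suppose $F\equiv L$. By the claim, $L\in\mathcal C_{r,n}$ and the two fields have a common equation. By Corollary \ref{cor:definable}(3), for each $m$ there is a sentence which says, in the members of $\mathcal C_{r,n}$, that there are $m$ constants algebraically independent over the prime field. Hence $\td(K)=\td(K')$.

Conversely, suppose that $\td(K)=\td(K')$ and that there is a common equation, given by $k$, $\iota$ and $f$. If $\td(K)$ is finite, then $K\cong K'$, and $F\cong L$ by the proof of (2). Otherwise Lemma \ref{lem:back-forth} gives $(K,\Fin(K),c)\equiv(K',\Fin(K'),\iota c)$, where $c$ is the tuple of coefficients of $f$. The formulas of the interpretation $\Gamma$ in the proof of Theorem \ref{thm:biint} define $K_f$ in the first structure and $K'_{\iota f}$ in the second. Hence $F\equiv L$.
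\end{proof}

\begin{cor}\label{cor:lefschetz}
Let $K$ be an algebraically closed field of characteristic zero and let $r\geq2$. Then $K(x_1,\ldots,x_r)\equiv\C(x_1,\ldots,x_r)$ if and only if $\td(K)=\infty$.
\end{cor}

\begin{proof}
The two fields have the common equation $f=\mathtt X_{r+1}$, so Theorem \ref{thm:classification}(1) applies.
\end{proof}

\begin{cor}\label{cor:rational}
For each $r\geq2$ there is a sentence without parameters which, for every algebraically closed field $K$, holds in a function field $L/K$ if and only if $L$ is purely transcendental of dimension $r$ over $K$.
\end{cor}

\begin{proof}
At least one $n\in\{3,4\}$ is not divisible by the characteristic. For this $n$ the curve $b^n=a^n+1$ has positive genus, so it has no non-constant point over $K(x_1,\ldots,x_r)$. Thus this field lies in $\mathcal C_{r,n}$. We take the disjunction, for $n=3,4$, of the sentences $\chi_{r,n}\land\exists t_1\ldots t_r\,\forall z\ z\in K(t)$.
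\end{proof}

\begin{exa}
A smooth complex cubic threefold is unirational but not rational \cite{CG}. Its function field and $\C(x_1,x_2,x_3)$ embed in each other over $\C$, but by Corollary \ref{cor:rational} they are not elementarily equivalent.
\end{exa}

The same argument describes the types of tuples.

\begin{cor}
Let $F/K$ be a function field of dimension at least two. Every orbit of the automorphism group of the field $F$ on $F^m$ is definable without parameters.
\end{cor}

\begin{proof}
Write $F=K(t)$, where $t$ is the image of $\mathtt X$ under a $K$-isomorphism $K_f\to F$. Given $a\in F^m$, write $a_j=p_j(t)/q_j(t)$ with $p_j,q_j\in K[\mathtt X]$. Let $c$ list the coefficients of $f$ and of all the $p_j,q_j$, and form $\theta$ for this tuple as in the proof of Theorem \ref{thm:classification}. Consider the set of $b\in F^m$ for which there are $c'$ and $t'$ such that
\[
\theta(c'),\qquad f_{c'}(t')=0,\qquad F=K(t'),\qquad q_{j,c'}(t')\,b_j=p_{j,c'}(t')\ \text{ for all }j.
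\]
This set is definable without parameters and contains $a$, so it contains the orbit of $a$. Conversely, given $b,c',t'$ as above, the proof of Theorem \ref{thm:classification} yields an automorphism of $F$ sending $c$ to $c'$ and $t$ to $t'$. It sends $a$ to $b$.
\end{proof}

\section{The theory of the complex function fields}\label{sec:complex}

We conclude by combining Theorem \ref{thm:biint} with the following results.

\begin{fact}[{\cite[Theorems 13.4, 10.8, 10.6 and Proposition 11.2]{BG}}]\label{fact:BG}
Let $K$ be an algebraically closed field of characteristic zero.
\begin{enumerate}
\item $\Var(K)$ is bi-interpretable, with parameters, with $(K,\Fin(K))$.
\item If $\td(K)$ is $0$ or $\infty$, every subset of $\N^m\subseteq K^m$ definable with parameters in $(K,\Fin(K))$ is definable in $(\N,+,\cdot)$.
\item The theory of $(\C,\Fin(\C))$ is axiomatized by a recursive theory $T_{\mathrm{rec}}$ together with the set $T_\N$ of true sentences of arithmetic, relativized to $\N$.
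\end{enumerate}
\end{fact}

\begin{cor}
Let $F/K$ be a function field of characteristic zero and dimension $r\geq2$.
\begin{enumerate}
\item The field $F$ is bi-interpretable, with parameters, with the poset $\Var(K)$.
\item If $\td(K)$ is $0$ or $\infty$, the subsets of $\N^m\subseteq F^m$ definable with parameters in $F$ are exactly those definable in $(\N,+,\cdot)$.
\item The theory of $\C(x_1,\ldots,x_r)$ is axiomatized by a recursive set of sentences together with the translation of $T_\N$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Compose the bi-interpretations of Theorem \ref{thm:biint} and Fact \ref{fact:BG}(1).

(2) Through the interpretation $\Gamma$, a subset of $K^m$ which is definable in $F$ is definable in $(K,\Fin(K))$. So one inclusion follows from Fact \ref{fact:BG}(2). The other holds because $\Z$, and hence $\N$, is a definable subset of $F$ (Corollary \ref{cor:definable}).

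(3) Take $f=\mathtt X_{r+1}$ in the proof of Theorem \ref{thm:biint}, so that neither $\Delta$ nor $\Gamma$ has parameters. Consider the axioms which say of a field $M$ that:
\begin{itemize}
\item the formulas of $\Delta$ define a structure $\Delta(M)$;
\item $\Delta(M)$ is a model of $T_{\mathrm{rec}}\cup T_\N$;
\item for some tuple $t$, the formula found at the end of the proof of Theorem \ref{thm:biint} defines an isomorphism $\Gamma(\Delta(M))\to M$.
\end{itemize}
They hold in $\C(x_1,\ldots,x_r)$, and apart from the translation of $T_\N$ they form a recursive set. If $M$ satisfies them, then $\Delta(M)\equiv(\C,\Fin(\C))$ by Fact \ref{fact:BG}(3). Therefore $M\cong\Gamma(\Delta(M))\equiv\C(x_1,\ldots,x_r)$.
\end{proof}

\end{document}
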